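\documentclass[12pt]{amsart}
\usepackage{amssymb}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{MainTheorem}{Theorem}
\renewcommand{\theMainTheorem}{\Alph{MainTheorem}}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\numberwithin{equation}{section}

\newcommand{\eps}{\varepsilon}
\renewcommand{\phi}{\varphi}
\newcommand{\cS}{\mathcal{S}}

\begin{document}
\title[Rigidity and flexibility of entropies]{Rigidity and flexibility
of entropies for area preserving surface diffeomorphisms}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that if the metric and topological entropies of a $C^\infty$
area preserving diffeomorphism of a closed surface are equal and
positive, then the diffeomorphism has the least topological entropy in
its isotopy class. Neither hyperbolicity nor ergodicity is assumed. In
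particular, such an equality is impossible on the sphere. On the torus
it holds only for smooth conjugates of hyperbolic automorphisms, and on
all surfaces together the common value belongs to a countable set.

For diffeomorphisms isotopic to the identity, it follows that a
positive metric entropy is strictly smaller than the topological
entropy. We show that this is the only restriction on positive values
of the two entropies. We also observe that the rigidity disappears in
dimension three.
\end{abstract}

\maketitle

\section{Introduction}\label{s-intro}

Katok's flexibility program~\cite{BKRH} predicts that the numerical
invariants of a class of dynamical systems satisfy no relations beyond
a few known ones. The basic test case is the pair formed by the
topological entropy $a$ and the metric entropy $b$ of the natural
invariant measure, where the known relation is the Variational
Principle. Alsed\`a, Misiurewicz and P\'erez~\cite{AMP} confirmed the
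prediction for piecewise expanding unimodal maps: all pairs with
$0<b\le a\le\log2$ occur, including those on the diagonal $a=b$.

We take up the same question for smooth conservative diffeomorphisms,
the class for which the program was conceived, in the lowest dimension
where they can have positive entropy. Here the prediction fails on the
diagonal. Our main result (Theorem~\ref{rigid}) says that if the two
entropies of a $C^\infty$ area preserving diffeomorphism of a closed
surface are equal and positive, then they equal the lower bound
imposed by the isotopy class. Thus their common value is a rational
multiple of the logarithm of a pseudo-Anosov or Anosov stretch factor.
On the sphere, and in the isotopy class of the identity on any surface,
the equality never holds. In these cases we find all the pairs of
positive entropies: they are exactly the pairs with $b<a$
(Theorem~\ref{flex}).

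Rigidity of this type is known for uniformly hyperbolic, holomorphic
and one-dimensional systems. Katok~\cite{K82} proved it for geodesic
flows on negatively curved surfaces, and for Anosov diffeomorphisms of
the torus it follows from~\cite{Ll,MM}. The matching flexibility
results are in~\cite{EK,BKRH,Er}. Absolutely continuous measures of
maximal entropy were classified by Zdunik~\cite{Zd} for rational maps,
by Cantat and Dupont~\cite{CD} for automorphisms of complex projective
surfaces, and by Dobbs~\cite{Do} for smooth unimodal maps. We know of
no earlier result for arbitrary smooth surface diffeomorphisms. The
problem is made accessible by the work of Buzzi, Crovisier and
Sarig~\cite{BCS1,BCS2} on their measures of maximal entropy.

Equality of the entropies implies that the expansion along unstable
manifolds is constant up to a measurable coboundary. This is a
statement about almost every point. The topology of the surface,
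however, is felt at exceptional points, where stable and unstable
directions become tangent. Such points do exist. In the examples
obtained by the blow-up of Katok and Lewis~\cite{KL} they fill curves
made of saddle connections. We show that saddle connections are the
only source of nonuniformity. They form a finite graph, and the
exponents of the saddles along this graph obey an exact identity
(Lemma~\ref{tau}). Because of this identity, an orbit that loses some
expansion can never make up for it later. Hence no expansion is ever
lost, and outside the graph we get continuous invariant line fields.

Section~\ref{s-def} contains definitions and the results that we
quote. In Section~\ref{s-hyp} we show that equality of the entropies
makes all invariant measures hyperbolic. Sections~\ref{s-branch}
and~\ref{s-chain} deal with saddles and their connections. We estimate
the derivative in Section~\ref{s-growth} and construct the line fields
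in Section~\ref{s-fields}. The examples are built in
Section~\ref{s-blow}, and the main theorems are stated and proved in
Section~\ref{s-main}. In Section~\ref{s-obs} we look at dimension
three.

\section{Definitions}\label{s-def}

Throughout, $M$ is a closed connected surface, $m$ is a probability
measure with a smooth positive density, called the \emph{area}, and $f$
is a $C^\infty$ diffeomorphism preserving $m$. Its topological and
metric entropies are $h(f)$ and $h_m(f)$. We use a Riemannian metric
whose area is $m$, so $Df^n(z)$ has the same norm as its inverse. The
\emph{exponent} of an ergodic measure is its nonnegative Lyapunov
exponent. The letter $C$ stands for various constants, and $A\asymp B$
means $A/C\le B\le CA$.

For a closed curve $\gamma$, let $\ell(\gamma)$ be the infimum of
lengths in its free homotopy class, and put
\[
h_*(f)=\sup_\gamma\limsup_{n\to\infty}\frac1n\log^+\ell(f^n\gamma).
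\]
This number depends only on the isotopy class of $f$. Like the
entropies, it is multiplied by $k$ when we pass to $f^k$, and does not
change when we lift $f$ to a finite cover. By the Nielsen--Thurston
theory~\cite{FLP}, $h(f)\ge h_*(f)$, and if $h_*(f)>0$ then some power
of $e^{h_*(f)}$ is the stretch factor of a pseudo-Anosov or Anosov map.

A \emph{saddle} is a hyperbolic periodic point $p$. Its \emph{branches}
are the components of $W^s(p)\setminus\{p\}$ and of
$W^u(p)\setminus\{p\}$. They divide a neighborhood of $p$ into four
\emph{sectors}. A \emph{connection} is an unstable branch that is also
a stable branch of some saddle. We denote by $W$ the union of all
connections and their endpoints.

The following theorem combines results of~\cite{BCS1}
and~\cite{BCS2}.

\begin{theorem}\label{bcs}
If $h(f)>0$, then $f$ has finitely many ergodic measures of maximal
entropy. For each such measure $\mu$ there are an irreducible countable
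Markov shift $(\Sigma,\sigma)$ and a H\"older map $\pi:\Sigma\to M$
with $\pi\sigma=f\pi$, which have the following properties.
\begin{enumerate}
\item[(a)] For every invariant measure on $\Sigma$, the map $\pi$ is
finite-to-one on a set of full measure. The measure of maximal entropy
$\hat\mu$ of $\Sigma$ projects to $\mu$.
\item[(b)] There is a H\"older invariant splitting $E^s\oplus E^u$ over
$\Sigma$, which is the Oseledets splitting for every invariant measure.
\item[(c)] The shift is strongly positively recurrent. Thus, for every
nonempty cylinder, the $\hat\mu$-measure of the set of sequences that
avoid it during $n$ steps decays exponentially with $n$.
\end{enumerate}
\end{theorem}

We also need a result from the theory of prime ends.

\begin{theorem}\label{prime}
Assume that $M$ is orientable, $f$ preserves orientation, and all
periodic points of $f$ are saddles. Let $K$ be an invariant continuum
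with more than one point. Each component of $M\setminus K$ has finitely
many ends. The frontier $Z$ of a periodic end either contains no
periodic point, or is a finite union of connections and their
endpoints.
\end{theorem}

When the prime end rotation number is rational, the second alternative
holds by the work of Mather~\cite{Ma}, as extended by Oliveira and
Contreras~\cite{OC}. When it is irrational, Koropecki, Le Calvez and
Nassiri~\cite{KLN} show that $Z$ has no periodic point, unless it is a
cellular continuum with exactly one. That exception cannot occur here.
Since there are no periodic prime ends, $Z$ would have fixed point
index $1$ for all iterates that preserve it, while a saddle has index
$-1$ for some of them.

We use Pesin theory freely; see~\cite{BP}. Two facts about a nonatomic
ergodic measure $\nu$ with positive exponent come from Katok's closing
lemma~\cite{K80}. First, its exponent is the limit of the exponents of
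a sequence of distinct saddles (see~\cite{WS}). Second, there are a
saddle orbit $O$ and arbitrarily small \emph{quadrilaterals} of $O$
with positive measure $\nu$ (see~\cite{BCS1}). A quadrilateral is an
open disk bounded by four arcs, lying alternately in $W^s(O)$ and
$W^u(O)$ and transverse at the corners.

Assume now that almost every point has a positive exponent. Then almost
all stable manifolds are covered by countably many \emph{stable boxes}.
A stable box $\cS$ is a measurable family of disjoint stable arcs that
in some chart are graphs over a common interval, with bounded $C^2$
norms, and whose holonomies between vertical segments are absolutely
continuous with Jacobians $\asymp1$. Length on a vertical segment
defines a measure $\vartheta$ on $\cS$. If $\gamma$ is a smooth curve
and $E$ is a Borel subset of $\gamma\cap\bigcup\cS$, then
\begin{equation}\label{e-cross}
\vartheta\{\varsigma\in\cS:\varsigma\cap E\ne\emptyset\}
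\le C\int_E|\gamma'\wedge\varsigma'|.
\end{equation}
Here $\gamma'$ and $\varsigma'$ are unit tangent vectors and $C$
depends only on $\cS$. Indeed, slopes vary continuously in the box.
Hence the arcs meeting $\gamma$ within distance $\delta$ of $z\in E$
cross the vertical line through $z$ in a set of length at most
$C\delta(|\gamma'\wedge\varsigma'|+o(1))$, and \eqref{e-cross} follows
by covering $E$. In particular, almost every stable manifold is
transverse to a given smooth curve. The same holds for unstable
manifolds.

\section{All measures are hyperbolic}\label{s-hyp}

From here to the end of Section~\ref{s-fields} we assume that $M$ is
orientable, $f$ preserves orientation, and
\[
h_m(f)=h(f)=h>0.
\]
We replace $f$ by an iterate whenever it is convenient.

Almost every ergodic component of $m$ has maximal entropy. By
Theorem~\ref{bcs}, there are only finitely many of them,
$m_1,\dots,m_q$. They are absolutely continuous, and by Pesin's formula
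each has exponent $h$. After passing to an iterate they are all
Bernoulli. The word \emph{typical} will refer to points of a suitable
invariant set of full area. A \emph{typical leaf} is a stable or
unstable manifold almost all of whose points are typical. Put
$\phi=\log\|Df|_{E^u}\|$.

\begin{lemma}\label{cob}
There is a measurable function $u$ with $\phi=h+u\circ f-u$ almost
everywhere. If $U$ is open and $m_i(U)>0$ for all $i$, then there are
$c>0$ and a measurable set $G\subset U$, on which $u$ is bounded, such
that
\begin{equation}\label{e-tail}
m\{z:f^k(z)\notin G\text{ for }0\le k<n\}\le Ce^{-cn}.
\end{equation}
\end{lemma}

\begin{proof}
Apply Theorem~\ref{bcs} to $m_i$, and consider $\phi$ as a H\"older
function on $\Sigma$. By (a), (b) and Ruelle's inequality, the entropy
of any invariant measure on $\Sigma$ is at most the integral of $\phi$.
For $\hat\mu$ there is equality. Thus $\hat\mu$ is an equilibrium
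measure both for $0$ and for $-\phi$. Two bounded H\"older potentials
with a common equilibrium measure on an irreducible Markov shift of
finite entropy differ by a constant and a continuous
coboundary~\cite{BS,Sa}. Hence $\phi=h+\hat u\circ\sigma-\hat u$ with
$\hat u$ continuous.

Averaging $\hat u$ over the finite fibers of $\pi$ gives a solution $u$
on $M$. The function $\hat u-u\circ\pi$ is invariant, so it is constant
almost everywhere. Choose a cylinder on which $\hat u$ is bounded and
whose image lies in $U$. By (c), we can take for $G$ the union over $i$
of these images, each restricted to the typical points of $m_i$.
\end{proof}

In particular, for typical $z$,
\begin{equation}\label{e-G}
\|Df^n(z)\|\ge e^{hn}/C\quad\text{if }z,f^n(z)\in G.
\end{equation}
Let $v^u\in E^u$ have length $e^u$, and let $v^s\in E^s$ satisfy
$|v^u\wedge v^s|=1$. These vectors are defined up to sign, and
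\begin{equation}\label{e-v}
Df\,v^u=\pm e^hv^u,\qquad Df\,v^s=\pm e^{-h}v^s.
\end{equation}
The next lemma is the usual Liv\v{s}ic argument.

\begin{lemma}\label{livsic}
The function $\log|v^u|$ is bounded on the typical points of any
compact arc of a typical unstable leaf. The same holds for $\log|v^s|$
on stable leaves.
\end{lemma}

\begin{proof}
The function $u=\log|v^u|$ is uniformly continuous on a set of measure
$m_i$ larger than $1/2$. Two typical points $x,y$ of the same unstable
leaf visit this set simultaneously at infinitely many negative times.
Therefore
\[
u(x)-u(y)=\sum_{k\ge1}\big(\phi(f^{-k}x)-\phi(f^{-k}y)\big),
\]
and this series converges locally uniformly along the leaf. For $v^s$
use $f^{-1}$.
\end{proof}

\begin{lemma}\label{slow}
There is $c_0>0$ such that, for large $n$, every set of area at least
$e^{-c_0n}$ contains a point $z$ with
$\max_{k\le n}\|Df^k(z)\|\ge e^{c_0n}$. Every ergodic measure of $f$
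has a positive exponent.
\end{lemma}

\begin{proof}
If $c_0$ is small, then by~\eqref{e-tail} such a set contains a typical
point $z$ that visits $G$ at some times $j\le n/3$ and $k\in[2n/3,n]$.
By~\eqref{e-G}, $\|Df^j(z)\|\,\|Df^k(z)\|\ge e^{hn/3}/C$. This proves
the first statement.

Let $z$ be an Oseledets regular point of a measure with exponent zero,
and let $\eps>0$. For large $n$ we have $\|Df^k(z)\|\le e^{\eps n}$ for
$k\le n$, and so $\|Df^{k-j}(f^jz)\|\le e^{2\eps n}$ for $j\le k\le n$.
By induction on $k\le n$, it follows that $\|Df^k\|\le2e^{\eps n}$ on
the ball of radius $e^{-5\eps n}$ around $z$. For small $\eps$ this
contradicts the first statement.
\end{proof}

Thus all periodic points are saddles, and each iterate of $f$ has
finitely many fixed points.

\begin{lemma}\label{separ}
If a closed set $\Gamma$ is disjoint from $W^s(x)$ for almost every
$x$, then each component of $M\setminus\Gamma$ has measure $0$ or $1$
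for each $m_i$. In particular, there are at most $q$ components.
\end{lemma}

\begin{proof}
Up to a null set, a component is a union of stable manifolds. Such sets
belong to the Pinsker algebra of $m_i$, which is trivial.
\end{proof}

\section{Branches of saddles}\label{s-branch}

Call an unstable branch \emph{active} if it meets $W^s(x)$ for a set of
points $x$ of positive area. Active stable branches are defined
symmetrically.

\begin{proposition}\label{active}
Every branch is active or is a connection.
\end{proposition}

\begin{proof}
Let $L$ be an unstable branch that is not active. We may assume that
$L$ is invariant. Then its closure $K$ is an invariant continuum.

We claim that $K$ carries no nonatomic ergodic measure. Suppose that
$\nu$ is one. By Lemma~\ref{slow} it has a positive exponent. Take a
quadrilateral $Q$ of a saddle orbit $O$ with $\nu(Q)>0$, so small that
its diameter is less than that of $L$ and $m_i(Q)<1$ for all $i$. Since
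$Q$ is open, $m_i(Q)>0$ for some $i$. By Lemma~\ref{separ}, the stable
manifolds of a set of positive area meet $\partial Q$. They miss
$W^s(O)$, so they meet $W^u(O)$, and almost all of them do so
transversally.

By the Inclination Lemma, every compact arc of $W^s(O)$ is therefore a
$C^1$ limit of arcs of typical stable leaves, and these leaves can be
taken disjoint from $L$. The branch $L$ has a point in $Q$ and a point
outside $\overline Q$. Replace the stable sides of $Q$ by such typical
arcs, so close to them that the new boundary still separates the two
points. Then $L$ meets an unstable side of the new quadrilateral. Being
a half-line in the same unstable manifold, it contains an endpoint of
this side. But the endpoint lies on one of the typical arcs. This
contradiction proves the claim.

In particular, $K$ has zero area. If $x$ is recurrent and $W^s(x)$
meets $K$, then $x\in K$. So Lemma~\ref{separ} applies, and
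$M\setminus K$ has finitely many components. As $K$ has empty interior,
it is the union of the frontiers of their finitely many ends. Each
frontier is invariant under an iterate of $f$, so by the claim it
contains a periodic point. By Theorem~\ref{prime}, $K$ is a finite
union of connections and their endpoints, and $L$ is one of these
connections. For stable branches use $f^{-1}$.
\end{proof}

\section{Chains of sectors}\label{s-chain}

Let $p$ be a saddle, and pass to an iterate fixing $p$ and its
branches. By Sternberg's theorem~\cite{St}, there are smooth
coordinates near $p$ in which
\[
f(X,Y)=\big(Xe^{\chi(XY)},Ye^{-\chi(XY)}\big).
\]
Here $\chi$ is a smooth function and $\chi(0)$ is the exponent of $p$.
In the sector $X,Y>0$ put
\[
I=XY,\qquad s=\log I,\qquad t^-=-\frac{\log Y}{\chi(I)},\qquad
t^+=\frac{\log X}{\chi(I)}.
\]
We call $(t^-,I)$ the \emph{incoming} and $(t^+,I)$ the \emph{outgoing}
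coordinates. In both, $f$ acts by $(t,I)\mapsto(t+1,I)$. Using this, we
extend them to one-sided neighborhoods of compact arcs of the stable
and the unstable branch, respectively. They are smooth up to $I=0$, and
$t^+=t^-+s/\chi(e^s)$.

If the unstable branch of the sector is a connection, then on the same
side of it there is a next sector, at the other endpoint. The change
from the outgoing coordinates of the first sector to the incoming
coordinates of the next one is smooth up to $I=0$. It preserves the
line $I=0$ and commutes with $t\mapsto t+1$. Hence, in the variables
$(t,s)$, it has bounded derivative and moves points by a bounded
amount.

A sequence of consecutive sectors is a \emph{chain}. If its saddles
have exponents $\chi_1,\dots,\chi_r$, put
\[
\tau=\frac1{\chi_1}+\dots+\frac1{\chi_r}.
\]
For small $I$, the change from the first incoming to the last outgoing
coordinates has the form
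\begin{equation}\label{e-chain}
(t,s)\longmapsto\big(t+\tau s+O(1),\,s+O(1)\big),
\end{equation}
and it has bounded derivative. Thus a point with bounded incoming
coordinate $t$ and small $I>0$ reaches a bounded outgoing coordinate
after $T=\tau|\log I|+O(1)$ steps. Since $ds=dI/I$, at this point we
have
\begin{equation}\label{e-pass}
\|Df^T\|\le C/I,\qquad |Df^T\partial_t|\le C.
\end{equation}

\begin{lemma}\label{tau}
No chain closes up into a cycle, and $\tau=1/h$ for every maximal
chain.
\end{lemma}

\begin{proof}
Suppose that a chain is a cycle. Going around it $j$ times, we get a
chain with $\tau$ multiplied by $j$. The points with incoming
coordinates $0\le t<1$ and $\eps\le I\le2\eps$ form a set of area
$\asymp\eps$. Each time they pass along a connection, the derivative
accumulated so far is at most $C_j/\eps$, by~\eqref{e-pass}.
Consecutive such moments are $O(|\log\eps|)$ steps apart. So for small
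$\eps$ the derivative stays below $\eps^{-C}$ during
$j\tau|\log\eps|/2$ steps, with $C$ independent of $j$. For large $j$
this contradicts Lemma~\ref{slow}.

All saddles of a chain are fixed by the same iterate, so a maximal
chain is finite. It begins with a stable branch and ends with an
unstable branch, and by Proposition~\ref{active} both are active.
Choose an arc $\alpha$ of a typical unstable leaf that crosses the
first branch transversally. Choose a stable box $\cS$ with
$\vartheta(\cS)>0$, whose arcs cross a short piece of the last branch
transversally and extend a definite distance on both sides of it. By
Lemma~\ref{livsic}, after shrinking $\cS$, we have $|v^s|\asymp1$ on
its arcs and $|v^u|\asymp1$ on $\alpha$.

Fix a large constant $B$. Let $\alpha_\eps$ be the part of $\alpha$ on
the side of the chain where $\eps\le I\le B\eps$. By~\eqref{e-chain},
for a suitable $T=\tau|\log\eps|+O(1)$ the curve $f^T\alpha_\eps$ runs
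along a bounded part of the last branch, at distance $O(\eps)$ from it,
and meets all arcs of $\cS$. By~\eqref{e-cross},
\[
\vartheta(\cS)\le C\int_{\alpha_\eps\cap f^{-T}(\bigcup\cS)}
|Df^T\alpha'\wedge\varsigma'|.
\]
By~\eqref{e-v}, the integrand is almost everywhere
$\asymp|Df^Tv^u\wedge v^s|=e^{hT}$. The length of $\alpha_\eps$ is
$\asymp\eps$, so $e^{hT}\ge1/(C\eps)$. On the other hand, the domain of
integration has positive length, and by~\eqref{e-pass} the integrand is
at most $C/\eps$. So $e^{hT}\le C/\eps$. Letting $\eps\to0$, we get
$h\tau=1$.
\end{proof}

\begin{proposition}\label{graph}
The set $W$ is a finite graph, possibly empty, and each of its
components contains a cycle. Every ergodic measure that is not carried
by $W$ has exponent $h$.
\end{proposition}

\begin{proof}
An endpoint $p$ of a connection belongs to a chain of length at least
$2$. By Lemma~\ref{tau} its exponent is larger than $h$, so none of its
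sectors is a maximal chain by itself. Hence both stable branches or
both unstable branches of $p$ are connections.

The saddles that can be reached from $p$ along connections are fixed by
one iterate of $f$. So, together with their connections, they form a
finite graph. This graph has no vertex of valence one, and therefore
contains a cycle. On a surface of genus $g$, the complement of $N$
disjoint simple closed curves has at least $N-g+1$ components. Typical
stable leaves miss $W$, so by Lemma~\ref{separ} there are only finitely
many such graphs.

Each sector of a saddle outside $W$ is a maximal chain, so such a
saddle has exponent $h$. The exponent of a nonatomic ergodic measure is
a limit of exponents of distinct saddles, and only finitely many
saddles lie in $W$.
\end{proof}

\section{Growth of the derivative}\label{s-growth}

Put $S=M\setminus W$, and pass to an iterate fixing all vertices of $W$
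and their branches. The sectors at the vertices form finitely many
maximal chains. The \emph{entrance} of such a chain is the set
$0\le t<1$, $0<I<\delta$ in its first incoming coordinates. A
\emph{passage} is an orbit segment that starts in an entrance and ends
when the last outgoing coordinate $t$ belongs to $[0,1)$. We place the
entrances and exits close to the vertices and take $\delta$ small, so
that different passages of one orbit do not overlap. By
Lemma~\ref{tau} and~\eqref{e-pass}, a passage of length $T$ satisfies
\begin{equation}\label{e-pass2}
I\asymp e^{-hT},\qquad\|Df^T\|\le Ce^{hT},\qquad
|Df^T\partial_t|\le C.
\end{equation}

A point of $S$ very close to $W$ lies in a very long passage, or on the
local stable or unstable manifold of a vertex. Thus, if $D\subset S$ is
a sufficiently large compact set, a long segment between consecutive
visits to $D$ is a passage, up to a bounded number of steps. An orbit
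in $S$ that stops visiting $D$ lies on a stable branch of a vertex.

\begin{lemma}\label{growth}
For every compact $D\subset S$ and $\eps>0$ there is $C$ such that
\[
e^{(h-\eps)n}/C\le\|Df^n(z)\|\le Ce^{(h+\eps)n}
\quad\text{whenever }z,f^n(z)\in D.
\]
\end{lemma}

\begin{proof}
Suppose that the upper bound fails. Then there are orbit segments of
lengths $n_k\to\infty$, with endpoints in $D$, along which some vector
is expanded by a factor at least $e^{(h+\eps)n_k}$. Changing the
segments by a bounded number of steps, which costs a constant factor,
we may assume that they contain no incomplete passages.

We work on the projective tangent bundle, with the continuous function
$\psi(v)=\log(|Df\,v|/|v|)$. Put mass $1/n_k$ at each iterate of our
vector, omitting the times that belong to passages of length at least
$T$. Along a subsequence, these measures converge for every integer $T$
to a measure $\nu_T$. By~\eqref{e-pass2},
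\[
h+\eps\le\int\psi\,d\nu_T+\Big(h+\frac CT\Big)(1-|\nu_T|),
\]
where $|\nu_T|$ is the total mass.

The measures $\nu_T$ increase with $T$ to a measure $\nu$. Each $\nu_T$
is invariant up to an error of mass $2/T$, so $\nu$ is invariant. The
support of each $\nu_T$ projects into $S$, so the projection of $\nu$
gives no mass to $W$. By Proposition~\ref{graph},
$\int\psi\,d\nu\le h|\nu|$. Letting $T\to\infty$ we get $h+\eps\le h$,
which is absurd.

For the lower bound, suppose that $z,f^n(z)\in D$ and
$\|Df^n(z)\|\le e^{(h-\eps)n}$ with $n$ large. Then
$\|Df^n\|\le2e^{(h-\eps)n}$ on a ball $B$ around $z$ of radius
$e^{-Cn}$. Choose the set $G$ of Lemma~\ref{cob} relatively compact in
$S$. The sets $G$, $B$ and $f^n(B)$ lie in a fixed compact subset of
$S$. By~\eqref{e-tail}, there is a constant $A$, independent of $n$,
such that for some typical $y\in B$ and some $0\le j,k\le An$ the
points $f^{-j}(y)$ and $f^{n+k}(y)$ are in $G$. By~\eqref{e-G} and the
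upper bound, for every $\eta>0$,
\[
e^{h(j+n+k)}\le C_\eta\,e^{(h+\eta)(j+k)}e^{(h-\eps)n}.
\]
For $\eta=\eps/(4A)$ and large $n$ this is impossible.
\end{proof}

\section{Line fields and intersection numbers}\label{s-fields}

Let $e_n(z)$ be the direction most contracted by $Df^n(z)$. For a unit
vector $v$ at $z$ we have
\begin{equation}\label{e-angle}
\sin\angle(v,e_n(z))\le|Df^n v|\,/\,\|Df^n(z)\|.
\end{equation}

\begin{lemma}\label{fields}
The Oseledets field $E^s$ extends to a continuous invariant line field
on $S$. If $D\subset S$ is compact, $z,f^n(z)\in D$ and $n$ is large,
then
\begin{equation}\label{e-Es}
\angle(E^s(z),e_n(z))\le Ce^{-3hn/2},\qquad
\|Df^n|_{E^s(z)}\|\le Ce^{-hn/4}.
\end{equation}
The same holds for $E^u$ and $f^{-1}$.
\end{lemma}

\begin{proof}
We may assume that $D$ is large. Choose $\Lambda$ such that $f^{\pm n}$
and $Df^{\pm n}$ are Lipschitz with constant $e^{\Lambda n}$, and fix
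$A$ large in terms of $\Lambda$ and $h$. Let $z\in D$, and let $n<n'$
be consecutive times of its visits to $D$, with $n$ large. We claim
that
\begin{equation}\label{e-step}
\angle(e_n(z),e_{n'}(z))\le Ce^{-3hn/2}.
\end{equation}

For any two times of visits $n<n'\le2An$, consecutive or not,
\eqref{e-angle} and Lemma~\ref{growth} give
\[
\sin\angle(e_n,e_{n'})\le
\frac{\|Df^{n'-n}(f^nz)\|}{\|Df^n(z)\|\,\|Df^{n'}(z)\|}
\le Ce^{-2hn+2\eps n'}.
\]
With $\eps$ small in terms of $A$, this is~\eqref{e-step}.

If $n'>An$, the orbit starts a long passage at time $n+O(1)$. Let
$v(z)$ be the unit vector at $z$ whose image in the entrance is
parallel to $\partial_t$. By~\eqref{e-pass2},
$|Df^{n'}v(z)|\le Ce^{\Lambda n}$. So~\eqref{e-angle} and
Lemma~\ref{growth} give
\begin{equation}\label{e-deep}
\angle(v(z),e_{n'}(z))\le Ce^{-hn'/2}.
\end{equation}
Now move the point in the entrance, keeping $t$ constant, to a level
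$I$ for which the passage ends between the times $An$ and $2An$. This
is a move by at most $Ce^{-h(A-1)n}$, and it replaces $z$ by a nearby
point $y$. As $A$ is large, $e_n(y)$ and $v(y)$ are within $Ce^{-2hn}$
of $e_n(z)$ and $v(z)$. Both preceding estimates apply to $y$, with a
slightly larger compact set. They show that
\begin{equation}\label{e-near}
\angle(e_n(z),v(z))\le Ce^{-3hn/2}.
\end{equation}
Together with~\eqref{e-deep}, this proves the claim. The argument
for~\eqref{e-near} also works when $n$ is the last visit. In that case
$z$ is on a stable branch of a vertex and $v(z)$ is tangent to it.

Define $E^s(z)$ as this tangent direction if $z$ is on such a branch,
and as the limit of $e_n(z)$ along the times of visits otherwise.
Summing~\eqref{e-step}, and using~\eqref{e-near} at a last visit, we
get the first inequality of~\eqref{e-Es}. The second follows from it
and Lemma~\ref{growth}. Enlarging $D$ does not change $E^s$, so $E^s$
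is defined on all of $S$.

At a point with infinitely many visits, $E^s$ is continuous
by~\eqref{e-Es} and the continuity of $e_n$. Points close to a point
$z$ of a stable branch of a vertex either lie on that branch, or start
a very long passage within a bounded time. For the latter, $E^s$ is
close to $v$ by~\eqref{e-deep} and~\eqref{e-Es}, and $v$ is close to
$v(z)$. So $E^s$ is continuous at $z$ too. At typical points it is the
Oseledets direction, and by continuity it is invariant everywhere.
\end{proof}

Typical leaves lie in $S$ and are tangent to the respective fields. The
two fields are distinct at every point of a typical leaf. Indeed, the
orbit of such a point visits a compact subset of $S$ at two arbitrarily
distant times, between which $E^s$ is contracted and $E^u$ is expanded.

By Lemma~\ref{separ}, each component $S_0$ of $S$ carries one of the
measures $m_i$, and so is invariant. Let $\tilde S$ be the space of
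points of $S_0$ together with orientations of $E^s$ and $E^u$. It is a
four-fold cover of $S_0$, possibly disconnected, and $Df$ defines a
lift $\tilde f$ of $f$. We denote algebraic intersection numbers in
$\tilde S$ by a dot.

\begin{lemma}\label{inter}
There are closed curves $\alpha,\beta$ in $\tilde S$ such that
\[
\limsup_{n\to\infty}\frac1n\log|\tilde f^n\alpha\cdot\beta|\ge h.
\]
\end{lemma}

\begin{proof}
Take a small square $R$ around a typical point of $m_i$, in coordinates
in which $E^u$ is almost horizontal and $E^s$ is almost vertical. Let
$R'$ be a much smaller concentric square.

Call a compact piecewise smooth curve $\gamma$ in $\tilde S$
\emph{good} if it contains an arc of an unstable leaf typical for
$m_i$, the two fields are distinct along it, and its tangent vectors
point strictly to the same side of $E^s$ as the oriented $E^u$. Let
$\gamma$ be good, let $\eps>0$, and fix a compact subset of $\tilde S$.
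Suppose that $n$ is large, $z\in\gamma$, and $\tilde f^n(z)$ is in this
compact set. By~\eqref{e-Es}, the angle between $\gamma'(z)$ and
$e_n(z)$ is bounded below. So by Lemma~\ref{growth} the image of
$\gamma'(z)$ has length at least $e^{(h-\eps)n}$. Its direction is
close to the one most contracted by $Df^{-n}$, hence to $E^u$. The same
is true for the image of $E^u(z)$, which lies on the same side of
$e_n(z)$. Thus the image of $\gamma'(z)$ is close to the \emph{oriented}
$E^u$.

By the Ergodic Theorem, the length of the set of $z\in\gamma$ for which
$\tilde f^n(z)$ lies over $R'$ does not tend to $0$. Hence, for
infinitely many $n$, the curve $\tilde f^n\gamma$ crosses some lift of
$R$ horizontally, through the lift of $R'$, at least $e^{(h-2\eps)n}$
times.

Apply this first to an arc of a typical unstable leaf. We get an arc of
such a leaf that crosses the same lift of $R$ twice, in the same
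direction. Joining the two crossings by an almost horizontal segment,
we get a good closed curve $\alpha$. In the same way, using $f^{-1}$,
we get a closed curve that crosses a lift of $R$ vertically and is
everywhere transverse to $E^u$, always from the same side. The deck
transformations give such a curve for each lift of $R$.

Now take $\gamma=\alpha$. For large $n$, all intersections of
$\tilde f^n\alpha$ with any one of these four curves have the same
sign. Every horizontal crossing of a lift of $R$ gives an intersection
with the corresponding curve. So one of the four curves can be taken as
$\beta$.
\end{proof}

\section{Blowing up}\label{s-blow}

We now drop the assumptions of Section~\ref{s-hyp} and turn to
examples. The construction below is the volume preserving blow-up of
Katok and Lewis~\cite{KL}. Similar surgeries on Anosov maps were used
in~\cite{Pr,BT} to create islands.

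Let $\Phi$ be an orientation preserving pseudo-Anosov or Anosov map
with stretch factor $\lambda$. Mark a nonempty finite invariant set
containing the singularities; one-prong singularities are allowed. Near
a marked point take the flat polar coordinates $(r,\theta)$ and put
$J=r^2/2$. The flat area is $dJ\,d\theta$. Up to a rotation by a
multiple of $\pi$, the map $\Phi$ is the time-one map of the
Hamiltonian flow of $H=J\sin2\theta\cdot\log\lambda$, that is, of
\begin{equation}\label{e-flow}
\dot J=2J\cos2\theta\cdot\log\lambda,\qquad
\dot\theta=-\sin2\theta\cdot\log\lambda.
\end{equation}
These formulas are smooth for all real $J$. So, replacing each marked
point by the circle $J=0$, we get a smooth area preserving
diffeomorphism of a surface with boundary. The circles carry no
entropy, so both entropies of this diffeomorphism are $\log\lambda$.

\begin{proposition}\label{blow}
\textup{(a)} For every $\lambda$ as above, there is a $C^\infty$ area
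preserving diffeomorphism $f$ of a closed surface with
$h(f)=h_m(f)=\log\lambda$.

\textup{(b)} There is $\lambda>1$ such that for every $\eps>0$ some
$C^\infty$ area preserving diffeomorphism $g$ of the disk, equal to the
identity near the boundary, has $h(g)=\log\lambda$ and
$h_m(g)>(1-\eps)\log\lambda$.
\end{proposition}

\begin{proof}
The flow~\eqref{e-flow} commutes with $J\mapsto-J$. Hence the blown-up
map extends smoothly to the double of the surface, which proves (a).

For (b), take the map of the sphere $\mathbb T^2/\{\pm1\}$ induced by a
hyperbolic automorphism that fixes the four points of order at most
$2$. Blow up these points. Fill each hole with the disk
$-\delta\le J\le0$, whose center is $J=-\delta$. Extend the map by the
flow of $H$ multiplied by a function of $J$ that equals $1$ near $0$
and vanishes near $-\delta$. The added disks carry no entropy, and
their area is small with $\delta$. Finally, remove a small disk around
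one of the centers, where the map is the identity.
\end{proof}

\section{Main Theorems}\label{s-main}

We begin with rigidity.

\begin{MainTheorem}\label{rigid}
Let $f$ be a $C^\infty$ area preserving diffeomorphism of a closed
connected surface $M$, with $h_m(f)=h(f)>0$. Then $h(f)=h_*(f)$, so $f$
has the least topological entropy in its isotopy class. If $M$ is
orientable, then one of the following holds.
\begin{enumerate}
\item[(a)] $M$ is the torus and $f$ is $C^\infty$ conjugate to a
hyperbolic automorphism.
\item[(b)] $M$ has genus at least $2$, and the saddle connections of
$f$ form a nonempty finite graph. On its complement, the stable and
unstable directions extend to continuous line fields, and all ergodic
measures have exponent $h(f)$.
\end{enumerate}
\end{MainTheorem}

\begin{proof}
Passing to the orientable double cover if necessary, and to an iterate,
we are in the setting of Sections~\ref{s-hyp}--\ref{s-fields}.

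Suppose that $W$ is empty. Then $M$ carries a line field, so it is the
torus. Lemma~\ref{fields} with $D=M$ shows that $f$ is Anosov. It is
topologically conjugate to an automorphism, whose exponent is $h(f)$
and also $h_*(f)$. By Proposition~\ref{graph}, all periodic orbits of
$f$ have this exponent. By~\cite{Ll,MM}, the conjugacy is $C^\infty$.

Suppose that $W$ is not empty. Finite covers of a disk or an annulus
have zero intersection form. So by Lemma~\ref{inter} every component of
$S$ has negative Euler characteristic. By Proposition~\ref{graph}, the
Euler characteristic of $W$ is not positive. Hence that of $M$ is
negative, and (b) follows from Proposition~\ref{graph} and
Lemma~\ref{fields}.

Every component of $W$ contains a cycle. If a boundary circle of a
regular neighborhood of $W$ bounded a disk in $M$, then, looking at an
innermost component of $W$ in this disk (if there is one), we would
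find a component of $S$ that is a disk. Therefore each component $S_0$
of $S$ is incompressible in $M$.

Give $M$ a hyperbolic metric. The cover of $M$ corresponding to
$\pi_1(S_0)$ is homeomorphic to $S_0$, and its closed geodesics lie in
a compact core. Take the curves of Lemma~\ref{inter}, and let
$\alpha_0$ be the projection of $\alpha$. Replacing $f^n\alpha_0$ by
the homotopic geodesic in this core, we see that
$|\tilde f^n\alpha\cdot\beta|\le C\ell(f^n\alpha_0)$. Thus
$h_*(f)\ge h(f)$, and the opposite inequality always holds.
\end{proof}

It follows that if $h_m(f)=h(f)=a>0$, then some power of $e^a$ is a
stretch factor, so only countably many values $a$ are possible.
Proposition~\ref{blow}(a) shows that stretch factors do occur, and that
case (b) is not empty.

The second theorem is the counterpart for surfaces of the result
of~\cite{AMP}.

\begin{MainTheorem}\label{flex}
Let $M$ be a closed connected surface and let $a,b>0$. There exists a
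$C^\infty$ area preserving diffeomorphism $f$ of $M$, isotopic to the
identity, with $h(f)=a$ and $h_m(f)=b$, if and only if $b<a$. On the
sphere, the projective plane and the Klein bottle, the same holds with
no condition on the isotopy class.
\end{MainTheorem}

\begin{proof}
If $f$ is isotopic to the identity, then $h_*(f)=0$. This is also true
for every $f$ on the three listed surfaces, because their mapping class
groups are finite. So $b<a$ is necessary, by the Variational Principle
and Theorem~\ref{rigid}.

Let $0<b<a$. Take $\lambda$ and $g$ from Proposition~\ref{blow}(b), and
positive integers $j,k$ with $b<(j/k)\log\lambda<a$. Consider a twist
of the disk that preserves concentric circles, is the identity near the
boundary, and is the rotation by $2\pi/k$ on a subdisk of almost full
area. Compose it with a copy of $g^j$ supported in a disk that fills
almost all of one of the $k$ sectors of this subdisk. The resulting map
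$g_1$ has $h(g_1)=(j/k)\log\lambda$. If the losses of area and $\eps$
are small, then $h_m(g_1)>b$. This step plays the role of the root
construction in~\cite{AMP}.

Next, join the identity to a high iterate of $g$ by a smooth path of
area preserving diffeomorphisms equal to the identity near the
boundary. Topological entropy is continuous on $C^\infty$ surface
diffeomorphisms~\cite{K80,Ne}. So some map $g_2$ on this path has
$h(g_2)=a$.

Put copies of $g_1$ and $g_2$ on disjoint disks in $M$, of areas $p_1$
and $p_2$, and extend by the identity. Any $p_1,p_2>0$ with $p_1+p_2<1$
are possible. The resulting map $f$ has $h(f)=a$ and
$h_m(f)=p_1h_m(g_1)+p_2h_m(g_2)$. For suitable $p_1,p_2$ the last
number is $b$.
\end{proof}

Two things are not proved here. The examples in Theorem~\ref{flex} are
not ergodic. Also, in case (b) of Theorem~\ref{rigid} we have not shown
that $f$ is smoothly conjugate, outside the graph, to a pseudo-Anosov
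map with its marked points removed, although we expect that it is.

\section{An observation in dimension three}\label{s-obs}

On a surface, the circles created by blowing up must be glued to
something, and this is where the restrictions come from. With one more
dimension they can be closed up by rotating around them.

\begin{proposition}
For every $a>0$ there is a $C^\infty$ volume preserving diffeomorphism
of the three-sphere, isotopic to the identity, whose topological and
metric entropies both equal $a$.
\end{proposition}

\begin{proof}
Blow up the origin for the automorphism
$\left(\begin{smallmatrix}2&1\\1&1\end{smallmatrix}\right)$ of the
torus, and take the suspension flow. Near the boundary there are
coordinates $(J,\theta,t)$, with $t\in\mathbb R/\mathbb Z$, in which
this flow is given by~\eqref{e-flow} and $\dot t=1$. The invariant
volume is $dJ\,d\theta\,dt$. Collapse the $t$-circles in the boundary
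to points. It is classical that the result is the three-sphere, with
the boundary collapsed onto the figure-eight knot (see~\cite{BW}).

Near the knot use the coordinates $\theta$ and $w=\sqrt J\,e^{2\pi it}$.
In them the volume is smooth and positive, and
$\dot w=(2\pi i+\cos2\theta\cdot\log\lambda)\,w$. So the flow is smooth.
The knot carries no entropy, and on its complement we have the
suspension flow. Hence both entropies of the time-$T$ map are
$T\log\lambda$, and we take $T=a/\log\lambda$.
\end{proof}

Thus the diagonal, which is forbidden on the two-sphere, is completely
filled on the three-sphere, as it is for unimodal maps up to the bound
$\log2$.

\end{document}
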